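\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\xc}{\mathrm{xc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ls}{\lesssim}
\newcommand{\m}{\mathfrak m}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}

\title[Asymptotic velocities in density functional theory]{Asymptotic velocities and clusters in time-dependent density functional theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

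\begin{document}

\begin{abstract}
We study large solutions of the time-dependent Kohn--Sham and Hartree--Fock equations for molecules, with Coulomb forces, attractive exchange, and clamped or moving nuclei. For every solution bounded in the energy space, we prove that the distribution of $x/t$ converges and that each nucleus has an asymptotic velocity. No smallness, symmetry or sign condition is imposed. For data of finite variance we prove an exact energy balance, and show that the electrons move freely, in time average, away from the atoms of the limiting distribution. For the Coulomb--Dirac functional we obtain a dichotomy: either a bound cluster persists for all time, or the solution disperses at a polynomial rate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The equation}
Time-dependent density functional theory describes the electrons of a molecule by a trace class operator $\gamma(t)\ge0$ on $L^2(\R^3)$, with density $\rho(t,x)=\gamma(t;x,x)$. It evolves by
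\begin{equation}\label{KS}
i\partial_t\gamma=[h_\gamma,\gamma],\qquad
h_\gamma=-\tfrac12\Delta+U+w*\rho+\xc(\rho)-\sigma\,w(x-y)\gamma(x,y).
\end{equation}
The last term denotes the operator with that kernel, $\sigma\in\R$, and
\[
U=-\sum_k Z_k\,w(x-X_k)
\]
is the potential of finitely many nuclei, possibly none. The nuclei are either all \emph{clamped}, or all \emph{moving} with masses $M_k>0$:
\begin{equation}\label{Newton}
M_k\ddot X_k=-Z_k\int\nabla w(x-X_k)\rho\,dx-\sum_{l\ne k}Z_kZ_l\nabla w(X_k-X_l).
\end{equation}
The main example is the \emph{Coulomb--Dirac model}
\begin{equation}\label{CD}
w=|x|^{-1},\qquad \xc(\rho)=-\lambda\rho^{1/3},\qquad \lambda\ge0,\quad Z_k>0 .
\end{equation}
For $\sigma=0$ this is the Kohn--Sham equation with Dirac exchange. For $\lambda=0$, $\sigma=1$ it is the Hartree--Fock equation.

The long-time theory of \eqref{KS} was begun by Pusateri and Sigal \cite{PS}, who proved scattering for weak short-range self-interactions without nuclei. They conjectured modified scattering in the long-range case, and asked about external potentials and about systems with several kinds of particles. Modified scattering for small localized data, again without nuclei, was proved by Nguyen and You \cite{NY} for the Hartree term, and by Kawamoto, Lee, Yang and You \cite{KLYY} with the exchange term of \eqref{CD}; see also \cite{KLYY2} for Hartree--Fock. All these solutions disperse completely. For large solutions with an attracting nucleus, Lenzmann and Lewin \cite{LL} bounded the time average of the charge near the nucleus in Hartree theory.

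For large solutions one expects a breakup into fragments and radiation. In linear $N$-body theory this is asymptotic completeness \cite{SS,Graf,Der}, and a basic step there is the existence of the asymptotic velocity $\lim x/t$. A classical counterpart is \cite{MS}. For the mass-supercritical nonlinear Schr\"odinger equation in dimensions $d\ge5$, Tao \cite{Tao} showed that a bounded solution consists of a free wave and finitely many localized pieces, and raised the question of whether the pieces move linearly. Free channels were constructed in great generality by Liu and Soffer \cite{LS} and by Soffer and Wu \cite{SW}. Closest to the present paper in spirit are the recent works of Jia \cite{Jia}, who analyses limits of the mass distribution in the variable $x/t$ for the $H^{1/2}$-critical focusing equation, and of Hassell, Jia and Wu \cite{HJW} on scattering in space-time cones.

Equation \eqref{KS} with \eqref{CD} differs from these models in two ways. Its forces are long-range. It is also mass-subcritical, so an arbitrarily small mass can bind. Thus there is no bound on the number of fragments, and small-data theory does not apply in regions of small mass.

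\subsection{Results}
We assume that $w$ is real, even and $C^1$ away from $0$, that $\xc$ is real and continuous, and that
\begin{equation}\label{hyp}
|w(x)|+|x||\nabla w(x)|\ls |x|^{-\alpha}+|x|^{-1},\qquad |\xc(\rho)|\ls\rho^\beta+\rho ,
\end{equation}
for some $0<\alpha\le\frac12$ and $0<\beta\le1$. This allows $w=\lambda_1|x|^{-s}$ for all $0<s\le1$ and $\xc=\lambda_2\rho^\beta$, with couplings of any size and sign.

By a solution we mean $\gamma=\kappa\kappa^*$, where $\kappa(t)$ is a continuous family of Hilbert--Schmidt operators solving $i\partial_t\kappa=h_\gamma\kappa$ for $t\ge0$, and where moving nuclei obey \eqref{Newton}. We call it \emph{bounded} if, for some $B$,
\begin{equation}\label{bdd}
\sup_{t\ge0}\Big(\Tr(1-\Delta)\gamma+\sum_k|\dot X_k|+\sum_{k\neq l}|X_k-X_l|^{-1}\Big)+\sum_k|X_k(0)|\le B .
\end{equation}
For \eqref{CD} with clamped nuclei, \emph{every} finite-energy datum generates a unique bounded solution, which conserves energy (Proposition \ref{exist}). For \eqref{CD} with moving nuclei, \eqref{bdd} follows from conservation of energy. We do not discuss existence in that case; see \cite{CL} for Hartree--Fock.

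Put $M_k=0$ for clamped nuclei, and define
\[
\mu_t=t^3\rho(t,tv)\,dv,\qquad \nu_t=\mu_t+\sum_kM_k\delta_{X_k(t)/t}.
\]

\begin{thm}[Asymptotic velocities]\label{T1}
Assume \eqref{hyp}. For every bounded solution there are a measure $\mu$ on $\R^3$ of mass $\Tr\gamma$ and vectors $V_k$ such that
\[
\lim_{t\to\infty}\int f(x/t)\,\rho(t,x)\,dx=\int f\,d\mu,\qquad \lim_{t\to\infty}\frac{X_k(t)}t=V_k ,
\]
for all bounded continuous $f$.
\end{thm}

We write $\nu=\mu+\sum M_k\delta_{V_k}$. An atom $v$ of $\mu$ describes a \emph{cluster}: a charge $\mu(\{v\})$ that stays within distance $o(t)$ of $vt$. In particular, each fragment of a dissociating molecule has a definite limiting velocity and charge.

To describe the energy, let $q=\rho\,dx-\sum Z_k\delta_{X_k}$, $G(\rho)=\int_0^\rho\xc$ and $D=\nabla-ix/t$. Set
\begin{align*}
\cV&=\frac12\iint_{x\ne y}w(x-y)\big(dq(x)dq(y)-\sigma|\gamma(x,y)|^2dxdy\big)+\int G(\rho)\,dx,\\
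E&=\tfrac12\Tr(-\Delta\gamma)+\tfrac12\sum M_k|\dot X_k|^2+\cV,\\
\cK&=\tfrac12\|D\psi\|_2^2+\tfrac12\sum M_k|\dot X_k-X_k/t|^2,
\end{align*}
where $\psi(t,x)=\kappa(t;x,\cdot)$. Thus $\cK$ is the kinetic energy relative to free expansion. A solution has \emph{finite variance} if $\int|x|^2\rho(0,x)\,dx<\infty$.

\begin{thm}[Energy balance and clusters]\label{T2}
Assume \eqref{hyp}, and consider a bounded solution of finite variance.
\begin{enumerate}
\item[(i)] $\int|v|^2d\nu_t\to\int|v|^2d\nu<\infty$. If $E$ is conserved, then the \emph{binding energy} $E_b=\lim_{t\to\infty}(\cK+\cV)$ exists, and
\[
E=\frac12\int|v|^2d\nu+E_b .
\]
\item[(ii)] For $0<\varepsilon<1$, let $S$ be the finite set consisting of $0$, the $V_k$, and the atoms of $\mu$ of mass greater than $\varepsilon$. For $\delta>0$ let $\Omega_\delta=\{v:\dist(v,S)\ge\delta\}$. Then, with $C$ independent of $\varepsilon$ and $\delta$,
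\begin{gather}
\limsup_{t\to\infty}\int_{t\Omega_\delta}\rho\,\big(\rho^\beta+\rho+|w|*\rho+|U|\big)\,dx\le C\varepsilon^{\beta/2},\label{offpot}\\
\limsup_{T\to\infty}\frac1T\int_T^{2T}\!\!\int_{t\Omega_\delta}|D\psi|^2\,dx\,dt\le C\varepsilon^{\beta/2}.\label{offkin}
\end{gather}
\end{enumerate}
\end{thm}

So no energy is lost to infinite velocity. Outside the clusters and the nuclei the interaction dies out, and the momentum equals $x/t$ in time average.

\begin{thm}[Dichotomy]\label{T3}
Consider the model \eqref{CD} with moving nuclei, with one nucleus clamped at the origin, or without nuclei. For a bounded, energy-conserving solution of finite variance we have $E_b\le0$ and
\[
\frac1T\int_1^T\cK\,dt\to-E_b,\qquad \frac1T\int_1^T\cV\,dt\to2E_b .
\]
Moreover:
\begin{enumerate}
\item[(i)] If $E_b<0$, then $\limsup_{t\to\infty}\cV(t)\le E_b$, and $\mu$ has an atom.
\item[(ii)] If $E_b=0$, then for $T\ge1$
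\[
\frac1T\int_1^T(\cK+|\cV|)\,dt\ls T^{-1/40},\qquad
\sup_{\operatorname{Lip}f\le1}\Big|\int f\,d(\nu_T-\nu)\Big|\ls T^{-1/80}.
\]
\item[(iii)] In the absence of moving nuclei, $E_b$ is an upper semicontinuous function of the datum in the norm $\|\psi_0\|_{H^1}+\|x\psi_0\|_2$. In particular, alternative {\rm(i)} is stable under small perturbations.
\end{enumerate}
\end{thm}

Since $\frac12\int|v|^2d\nu\ge E$, a system of positive energy always sends a positive mass to infinity at positive speed. We have not optimized the exponents in (ii).

These theorems stop short of asymptotic completeness. They do not describe the motion inside a cluster, and they do not show that the non-atomic part of $\mu$ comes from a modified free wave. In particular, we do not prove Conjecture 2 of \cite{PS}, which concerns modified scattering in trace norm. Theorem \ref{T1} gives the convergence of the velocity distribution in the whole three-dimensional range of that conjecture, for couplings of any size, including those for which bound states rule out modified scattering.

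The proofs have three ingredients.
\begin{itemize}
\item[(a)] The momentum on one side of a uniformly moving hyperplane can decrease only through attraction across it. This is the convexity behind Graf's propagation estimate \cite{Graf}. Graf's function avoids finitely many known collision planes, whereas our clusters are unknown and might be dense.
\item[(b)] We let the solution choose the hyperplane at each time, by maximizing over its velocity with a quadratic penalty. This is a sup-convolution, a device from the theory of viscosity solutions \cite{LaLi}. Taking a maximum preserves convexity in time, and the second-order condition at the maximizer forces a layer of width $L$ around the hyperplane to carry mass $O(L/t)$. This use of the sup-convolution is the main new step.
\item[(c)] The attraction across a layer is superlinear in the mass of the layer. By (b), it is therefore summable in time.
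\end{itemize}

\begin{remark}
With $\gamma$ of rank one and no nuclei, Theorems \ref{T1} and \ref{T2} apply to the focusing equation $i\partial_t\psi=-\frac12\Delta\psi-|\psi|^{2\beta}\psi$ with $0<\beta<2/3$, and to the gravitational Hartree equation. All $H^1$ solutions of these equations are bounded.
\end{remark}

Section \ref{S2} collects basic properties of \eqref{KS}. Section \ref{S3} states the main proposition and deduces Theorem \ref{T1}. Sections \ref{S4} and \ref{S5} contain local estimates and the virial identity, and Section \ref{S6} proves the main proposition. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S7}, and existence in Section \ref{S8}.

\section{Properties of the equation}\label{S2}

Implicit constants may depend on $B$ and on the parameters of the equation.

\medskip\noindent\textbf{Half-densities.}
The use of $\kappa$ comes from \cite{PS}. As in \cite{KLYY}, we regard it as a function $\psi(t,x)$ with values in a Hilbert space. Then $\rho=|\psi|^2$, $\gamma(x,y)=\langle\psi(y),\psi(x)\rangle$, and $i\partial_t\psi=-\frac12\Delta\psi+\cN$, where
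\[
\cN=(U+w*\rho+\xc(\rho))\psi-\sigma\int w(x-y)\gamma(x,y)\psi(y)\,dy .
\]
We have $|\gamma(x,y)|^2\le\rho(x)\rho(y)$, and Hardy's inequality gives
\begin{equation}\label{Hardy}
\sup_x\int|x-y|^{-2}\rho(y)\,dy\ls1 .
\end{equation}
Hence, pointwise,
\begin{equation}\label{Nprop}
|\cN-\xc(\rho)\psi|\ls(1+|U|)|\psi|,\qquad \im\langle\psi,\cN\rangle=0 .
\end{equation}
By \eqref{Hardy} and $H^1\subset L^6$, we also have $\cN\in L^\infty_tL^2_x$.

\medskip\noindent\textbf{Conservation of mass.}
Let $j=\im\langle\psi,\nabla\psi\rangle$, and set
\[
\m_t=\rho\,dx+\sum M_k\delta_{X_k},\qquad \pi_t=j\,dx+\sum M_k\dot X_k\delta_{X_k}.
\]
Then $\partial_t\m+\dv\pi=0$, and $\pi_t$ has bounded total variation. Testing against a cutoff at scale $r$ gives
\[
\m_t(|x|\ge2r)\le\m_0(|x|\ge r)+Ct/r ,
\]
so $(\nu_t)_{t\ge1}$ is tight. Similarly,
\begin{equation}\label{slow}
\Big|\frac d{dt}\int f\,d\nu_t\Big|\ls_f t^{-1}\qquad (f\in C^1_c).
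\end{equation}
For finite variance, testing against truncations of $|x|^2$ gives $\|x\psi(t)\|_2\le\|x\psi(0)\|_2+Ct$. Hence $\sup_{t\ge1}\int|v|^2d\nu_t<\infty$, and
\begin{equation}\label{ydef}
y(t):=\frac1{2t}\int|x|^2d\m_t\qquad\text{satisfies}\qquad y'=E-\cK-\cV .
\end{equation}

\medskip\noindent\textbf{Scaling.}
Consider \eqref{CD} with $\lambda>0$ and no nuclei. Take $\psi_0=m^{1/2}\ell^{-3/2}\phi(x/\ell)$ with $\phi$ a fixed bump function and $\ell=\ell_0m^{-1/3}$. Then
\[
E=m^{5/3}(c_1\ell_0^{-2}-c_2\lambda\ell_0^{-1})+O(m^{7/3}),\qquad c_1,c_2>0 .
\]
This is negative for large $\ell_0$ and small $m$, while $\|\psi_0\|_{H^1}+\|x\psi_0\|_2\to0$ as $m\to0$. So alternative (i) of Theorem \ref{T3} occurs for arbitrarily small data in this norm. Alternative (ii) occurs for the dispersing solutions of \cite{KLYY}.

\section{Strategy and main propositions}\label{S3}

\subsection{Moving hyperplanes}
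Fix a unit vector $e$, and write $x_1=e\cdot x$, $v_1=e\cdot v$. Fix a smooth convex $\varphi$ with $\varphi(z)=0$ for $z\le-1$ and $\varphi(z)=z$ for $z\ge1$. Let $0<h\le1$ and $b\ge h$, and let
\[
\cB=\{b,b+h,\dots,b+k_1h\},\qquad k_1\ge0,\qquad \Lambda=\max\cB+3 .
\]
One hyperplane ($k_1=0$) suffices for Theorem \ref{T1}. Many are needed for the energy balance. For $a\in\R$ and $t\ge1$ put
\begin{equation}\label{Rdef}
R_a(t,x)=h\sum_{c\in\cB}L\,\varphi\Big(\frac{x_1-(c+a)t}{L}\Big),\qquad L=\sqrt t .
\end{equation}
For finite variance we set $J_a(t)=\int R_a\,d\m_t$. In general this integral may diverge. We then subtract a (possibly infinite) constant by setting
\[
J_a(t)=\int\big(R_a(t,x)-R_0(1,x)\big)\,d\m_t+\int_1^t\!\!\int\nabla R_0(1,x)\cdot d\pi_s\,ds .
\]
In both cases
\begin{equation}\label{Jprop}
J_a'=\int\partial_tR_a\,d\m_t+\int\nabla R_a\cdot d\pi_t,\qquad J_a-J_{a'}=\int(R_a-R_{a'})\,d\m_t .
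\end{equation}
In particular $J_0(t)=O(t)$, and $J_a(t)$ is Lipschitz in $a$. For $K\ge1$ define
\[
I(t)=\max_{a\in\R}\Big(J_a(t)-\frac K2\,t\,a^2\Big).
\]

\begin{prop}[Almost convexity]\label{main}
Let $\theta=\min(\alpha,\beta/2)$, and let $A\ge\sup_{t\ge1}\int\min(|v|,\Lambda)^2d\nu_t$. There is a constant $C_1$, depending only on $A$, $B$ and the equation, with the following property. If $K\ge C_1/h$ and $Q=4K/h$, then
\begin{equation}\label{approx}
0\le I(t)-J_0(t)\le C_1t/K\qquad(t\ge1),
\end{equation}
and for all integers $n\ge C_1Q^2$,
\begin{equation}\label{convex}
I(n+1)-2I(n)+I(n-1)\ge-C_1Q^{1+\theta}n^{-1-\theta/2}.
\end{equation}
\end{prop}

The proof is in Section \ref{S6}. The right side of \eqref{convex} is summable and $I(n)=O(n)$. Therefore $I(n+1)-I(n)$ has a finite limit $d_\infty$, and for integers $n>n_0\ge C_1Q^2$,
\begin{equation}\label{slope}
\lim_{n'\to\infty}\frac{I(n')}{n'}=d_\infty,\qquad
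\frac{I(n)-I(n_0)}{n-n_0}\le d_\infty+CQ^{1+\theta}n_0^{-\theta/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $0<b<b'$ and $h=\min(b,1)$. Denote by $J^b$ and $J^{b'}$ the functions $J_0$ for $\cB=\{b\}$ and $\cB=\{b'\}$. By \eqref{slope} and \eqref{approx},
\[
\limsup_n J^b(n)/n-\liminf_n J^b(n)/n\le C_1/K
\]
for every large $K$. So $J^b(n)/n$ converges, and so does $J^{b'}(n)/n$. By \eqref{Jprop},
\[
\frac{J^b(n)-J^{b'}(n)}{hn}=\int\big((v_1-b)_+-(v_1-b')_+\big)\,d\nu_n+o(1).
\]
The integrand is bounded and continuous, so all weak limit points of the tight sequence $(\nu_n)$ give it the same integral. Divide by $b'-b$ and let $b'\downarrow b$. We find that all limit points agree on $\{v\cdot e>b\}$, for every $b>0$ and every $e$. They have the same total mass, so their one-dimensional marginals agree, and they coincide by the Cram\'er--Wold theorem. Thus $\nu_n$ converges to some $\nu$. By \eqref{slow} and tightness, $\nu_t\to\nu$.

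For a moving nucleus, every limit point of $X_k(t)/t$ is an atom of $\nu$ of mass at least $M_k$. There are finitely many such atoms, and the limit set of a bounded continuous path is connected. Hence $X_k(t)/t$ converges, and so does $\mu_t$. For clamped nuclei, $V_k=0$ and $\mu_t=\nu_t$.
\end{proof}

\subsection{A uniform one-sided bound}
Let $E_\infty=\frac12\int|v|^2d\nu$, which is finite for finite variance by Fatou's lemma. Put $c_0=\theta/(6+4\theta)$.

\begin{prop}\label{oneside}
For a bounded solution of finite variance and integers $n_0\ge1$, $n\ge2n_0$,
\begin{equation}\label{star}
\frac{y(n)-y(n_0)}{n-n_0}\le E_\infty+Cn_0^{-c_0}.
\end{equation}
The constant depends only on $B$, a bound for $\|x\psi(0)\|_2$, and the equation.
\end{prop}

\begin{proof}
Since $y'$ is bounded, we may assume that $n_0$ is large. Take $\cB=\{h,2h,\dots,k_2h\}$ with $h=n_0^{-c_0}$. By finite variance, $A$ and $C_1$ can be chosen independently of $h$ and $k_2$. Let $K=C_1/h$. Then $Q=4C_1h^{-2}$, so $n_0\ge C_1Q^2$ and
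\[
Q^{1+\theta}n_0^{-\theta/2}\ls h .
\]
The function $f_{k_2}(v)=h\sum_{k=1}^{k_2}(v_1-kh)_+$ has linear growth and increases with $k_2$. Its limit lies between $\frac12(v_1)_+^2-h(v_1)_+$ and $\frac12(v_1)_+^2$. Moreover
\[
0\le J_0(t)-t\int f_{k_2}\,d\nu_t\ls\sqrt t .
\]
Let $y_e(t)=\frac t2\int(v_1)_+^2d\nu_t$. Using \eqref{approx} and $n_0^{-1/2}\le h$, we obtain
\[
d_\infty\le\tfrac12\int(v_1)_+^2d\nu+Ch,\qquad I(n_0)\le y_e(n_0)+Chn_0,\qquad I(n)\ge n\int f_{k_2}\,d\nu_n .
\]
Insert these bounds in \eqref{slope} and let $k_2\to\infty$. Since $n\le2(n-n_0)$,
\[
\frac{y_e(n)-y_e(n_0)}{n-n_0}\le\frac12\int(v_1)_+^2d\nu+Ch .
\]
Summing over the six coordinate directions $e$ gives \eqref{star}.
\end{proof}

\section{Local density estimates}\label{S4}

\begin{lemma}\label{small}
Let $\|\psi\|_{H^1}^2\le B$, and let $Y\subset\R^3$ satisfy $\int_Y\rho\le m$. Then
\begin{gather}
(\rho^\beta+\rho)\mathbf 1_Y\le W_1+W_2,\qquad \|W_1\|_\infty+\|W_2\|_{3/2}\ls m^{\beta/2},\label{smallxc}\\
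\sup_x\int_Y\big(|x-y|^{-\alpha}+|x-y|^{-1}\big)\rho(y)\,dy\ls m^{1/2}.\label{smallH}
\end{gather}
\end{lemma}

\begin{proof}
Interpolation between $L^1$ and $L^3$ gives $\|\rho\|_{L^{3/2}(Y)}\ls\eta:=\min(m,1)^{1/2}$. Since
\[
\rho^\beta+\rho\le2\eta^\beta+2\eta^{\beta-1}\rho ,
\]
\eqref{smallxc} follows. For \eqref{smallH}, use $|x|^{-\alpha}\le1+|x|^{-1}$, the Cauchy--Schwarz inequality and \eqref{Hardy}.
\end{proof}

We will use the endpoint Strichartz estimate \cite{KT}. If $i\partial_tu+\frac12\Delta u=F_1+F_2$ on an interval containing $t_0$, then on that interval
\begin{equation}\label{Str}
\|u\|_{L^2_tL^6_x}\ls\|u(t_0)\|_2+\|F_1\|_{L^1_tL^2_x}+\|F_2\|_{L^2_tL^{6/5}_x}.
\end{equation}
It extends to Hilbert-space-valued functions by taking components and applying Minkowski's inequality.

\section{The virial identity}\label{S5}

Let $P(\rho)=\rho\,\xc(\rho)-G(\rho)$, so that $|P(\rho)|\ls\rho(\rho^\beta+\rho)$. We consider smooth weights $R(t,x)$ of two kinds:
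\begin{itemize}
\item the weights \eqref{Rdef};
\item for finite variance, $R=tf(x/t)$, with $f$ smooth and $f-\frac12|v|^2$ constant outside a compact set.
\end{itemize}
Let $J=\int R\,d\m_t$, renormalized as in Section \ref{S3} if necessary.

\begin{lemma}\label{virial}
The derivative $J'$ is locally absolutely continuous, and
\begin{equation}\label{vir}
J''=H_R-\frac14\int\Delta^2R\,\rho+\int\Delta R\,P(\rho)+F_R ,
\end{equation}
where
\begin{align*}
H_R&=\int\Big(R_{tt}\rho+2\nabla R_t\cdot j+\sum_{r,s}\partial_r\partial_sR\,\re\langle\partial_r\psi,\partial_s\psi\rangle\Big)dx\\
&\qquad+\sum_kM_k\big(R_{tt}+2\nabla R_t\cdot\dot X_k+\nabla^2R(\dot X_k,\dot X_k)\big)(t,X_k),\\
F_R&=-\frac12\iint_{x\ne y}(\nabla R(x)-\nabla R(y))\cdot\nabla w(x-y)\,\big(dq(x)dq(y)-\sigma|\gamma(x,y)|^2dxdy\big).
\end{align*}
For clamped nuclei there is an additional term of size $O(\sum_k|\nabla R(t,X_k)|)$.
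\end{lemma}

\begin{proof}
For a smooth vector field $\xi(x)$ that is bounded with all its derivatives,
\[
\frac d{dt}\int\xi\cdot j=\int\sum_{r,s}\partial_r\xi_s\re\langle\partial_r\psi,\partial_s\psi\rangle-\frac14\int\rho\,\Delta\dv\xi+\re\int\langle\cN,2\xi\cdot\nabla\psi+(\dv\xi)\psi\rangle .
\]
This is a direct computation for the spatial mollification of $\psi$. It passes to the limit in time-integrated form, because $\psi\in L^\infty_tH^1$ and $\cN\in L^\infty_tL^2$.

A real potential $W$ in $\cN$ contributes $\int W\dv(\xi\rho)$ to the last term. For $W=\xc(\rho)$ this equals $\int P(\rho)\dv\xi$. For $W=U+w*\rho$ it equals $-\int\rho\,\xi\cdot\nabla W$, which converges absolutely by \eqref{Hardy}. The nonlocal term contributes
\[
-\sigma\iint w(x-y)\dv_x\big(\xi(x)|\gamma(x,y)|^2\big)=\sigma\iint\xi(x)\cdot\nabla w(x-y)|\gamma(x,y)|^2 .
\]
Now differentiate $J'=\int R_t\,d\m_t+\int\nabla R\cdot d\pi_t$, using these formulas, the continuity equation and \eqref{Newton}. Symmetrizing the forces, with $\nabla w$ odd, gives \eqref{vir}. For clamped nuclei the terms $\nabla R(X_k)\cdot(\text{force on }X_k)$ are missing from the left side, and these forces are bounded by \eqref{Hardy} and \eqref{bdd}. For quadratic weights, cut off $R$ at a large radius and use dominated convergence.
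\end{proof}

We record the integrand of $H_R$ for our weights. If $R=L\varphi(z)$ with $z=(x_1-ct)/L$ and $L=L(t)$, put $c'=c+z\dot L$. Then
\[
\partial_1^2R=\frac{\varphi''}L,\qquad \partial_1R_t=-c'\frac{\varphi''}L,\qquad R_{tt}=c'^2\frac{\varphi''}L+\ddot L(\varphi-z\varphi'),
\]
so the integrand is
\begin{equation}\label{H1}
L^{-1}\varphi''(z)\,|(\partial_1-ic')\psi|^2+\ddot L\,(\varphi-z\varphi')\rho .
\end{equation}
If $R=tf(x/t)$, the integrand is
\begin{equation}\label{H2}
t^{-1}\sum_{r,s}\partial_r\partial_sf(x/t)\,\re\langle D_r\psi,D_s\psi\rangle .
\end{equation}
Finally, with $\bar q=\rho\,dx+\sum\delta_{X_k}$,
\begin{equation}\label{Fbound}
|F_R|\ls\iint_{x\ne y}|\nabla R(x)-\nabla R(y)|\,|\nabla w(x-y)|\,d\bar q(x)\,d\bar q(y).
\end{equation}

\section{Proof of Proposition \ref{main}}\label{S6}

In this section the implicit constants may depend on $A$, but not on $h$, $\cB$, $K$, $n$ or $C_1$. We take $C_1$ large.

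\medskip\noindent\emph{Step 1: the maximizer.}
The $l$-th smallest element of $\cB$ is at least $lh$. Hence
\[
|\partial_aR_a|\le t\big(\min(|x|/t,\Lambda)+|a|+1\big),\qquad\text{and so}\qquad |\partial_aJ_a|\ls t(1+|a|).
\]
At a maximizer $\partial_aJ_a=Kta$, so $|a|\ls1/K$. This gives \eqref{approx} and $|a|\le h/2$.

Fix $n\ge C_1Q^2$ and a maximizer $a$ at time $n$. The penalty is linear in $t$, so
\begin{equation}\label{disc}
\begin{split}
I(n+1)-2I(n)+I(n-1)&\ge J_a(n+1)-2J_a(n)+J_a(n-1)\\
&=\int_{n-1}^{n+1}(1-|t-n|)\,J_a''(t)\,dt .
\end{split}
\end{equation}
From now on $t\in[n-1,n+1]$. Put
\[
\Gamma_\delta=\{v:\dist(v_1,\cB+a)\le\delta\},\qquad \delta_0=2n^{-1/2},\qquad m=Qn^{-1/2}\le C_1^{-1/2}.
\]
We will bound the integral in \eqref{disc} from below by $-C(Q/n)m^\theta$, which is \eqref{convex}.

\medskip\noindent\emph{Step 2: the layers carry little mass.}
Let $\delta\ge n^{-1/2}$. By maximality,
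\[
J_{a+2\delta}(n)+J_{a-2\delta}(n)-2J_a(n)\le4Kn\delta^2 .
\]
Each summand of \eqref{Rdef} is convex in $a$, so its second difference is nonnegative. Let $r=n\delta\ge L(n)$ and $g(s)=L\varphi(s/L)$. For $|s|\le r$ we have $g(s+2r)=s+2r$ and $g(s-2r)=0$, and $g(s)\le(s+r)/2$ by convexity. Thus
\[
g(s+2r)+g(s-2r)-2g(s)\ge r\qquad(|s|\le r).
\]
By \eqref{Jprop} we conclude that $hn\delta\,\nu_n(\Gamma_\delta)\le4Kn\delta^2$, that is,
\begin{equation}\label{layer0}
\nu_n(\Gamma_\delta)\le Q\delta\qquad(\delta\ge n^{-1/2}).
\end{equation}

Taking $\delta=M_k/(2Q)$ shows that a moving nucleus has $X_k(n)/n\notin\Gamma_\delta$. A clamped nucleus has $X_k/n=O(1/n)$, whereas $\cB+a\subset[h/2,\infty)$ and $h\ge4/Q$. Also $X_k(t)/t-X_k(n)/n=O(1/n)$. Hence there is a constant $c_*\in(0,1)$ such that
\begin{equation}\label{nuclei}
X_k(t)/t\notin\Gamma_{2c_*/Q}\qquad\text{for all }k .
\end{equation}
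Note that $\delta_0$ is much smaller than both $c_*/Q$ and $h$, since $m$ is small.

Next we extend \eqref{layer0} to the time $t$. For $n^{-1/2}\le\delta\le1$, choose $0\le\chi(v_1)\le1$ equal to $1$ on $\Gamma_\delta$, supported in $\Gamma_{2\delta}$, and with $|\chi^{(l)}|\ls\delta^{-l}$. The function $u=\chi(x_1/t)\psi$ solves
\begin{equation}\label{cut}
i\partial_tu+\tfrac12\Delta u=\chi\cN+F,\qquad F=t^{-1}\chi'D_1\psi+\tfrac12t^{-2}\chi''\psi .
\end{equation}
On the support of $\chi'$ we have $|x_1|/t\le\Lambda$. Therefore $\|F\|_2\ls(n\delta)^{-1}\le\delta^{1/2}$. By \eqref{Nprop}, $\|u(t)\|_2\le\|u(n)\|_2+C\delta^{1/2}$. So
\begin{equation}\label{layer}
\int_{t\Gamma_\delta}\rho(t,x)\,dx\ls Q\delta\qquad(\delta\ge n^{-1/2}),
\end{equation}
the case $\delta>1$ being trivial.

\medskip\noindent\emph{Step 3: the local terms.}
Outside the layers $|x_1-(c+a)t|\le L$, the weight $R_a$ is locally affine in $(t,x)$. These layers are disjoint and lie in $t\Gamma_{\delta_0}$, so they contain no nuclei. Moreover $R_a$ vanishes near clamped nuclei. Thus Lemma \ref{virial} applies without the additional term, and \eqref{H1} gives
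\begin{equation}\label{lower}
J_a''\ge-Cn^{-3/2}-Cn^{-1/2}\int_{t\Gamma_{\delta_0}}\rho(\rho^\beta+\rho)\,dx-|F_{R_a}| .
\end{equation}

Take $u$ as in \eqref{cut} with $\delta=\delta_0$. By \eqref{layer}, its support carries mass $O(m)$. By \eqref{nuclei}, $|U|\ls1$ there. Hence \eqref{Nprop} gives
\[
\|\chi\cN-\xc(\rho)u\|_2+\|F\|_2\ls m^{1/2}.
\]
We estimate $\xc(\rho)u$ by \eqref{smallxc} and apply \eqref{Str} on $[n-1,n+1]$:
\[
\|u\|_{L^2_tL^6_x}\ls m^{1/2}+m^{\beta/2}\|u\|_{L^2_tL^6_x}.
\]
The left side is finite and $m$ is small, so $\|u\|_{L^2_tL^6_x}\ls m^{1/2}$. A second use of \eqref{smallxc} yields
\[
\int_{n-1}^{n+1}\!\!\int_{t\Gamma_{\delta_0}}\rho(\rho^\beta+\rho)\,dx\,dt\ls m^{\beta/2}\big(\|u\|^2_{L^2_tL^2_x}+\|u\|^2_{L^2_tL^6_x}\big)\ls m^{1+\beta/2}.
\]
Since $n^{-1/2}m=Q/n$, the first two terms of \eqref{lower} contribute $O((Q/n)m^{\beta/2})$ to \eqref{disc}.

\medskip\noindent\emph{Step 4: the pair forces.}
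We use \eqref{Fbound} and the bound
\[
|\nabla R_a(x)-\nabla R_a(y)|\ls\min\big(|x-y|/L,\ 1+|x-y|/t\big).
\]
The left side vanishes unless the segment from $x$ to $y$ meets a layer. In that case
\begin{equation}\label{both}
x/t,\ y/t\in\Gamma_{\delta_0+|x-y|/t}.
\end{equation}
By \eqref{nuclei}, a contributing pair with $|x-y|\le c_*t/Q$ contains no nucleus. We distinguish three ranges.

For $|x-y|\le L$, both points lie in $t\Gamma_{2\delta_0}$. By \eqref{hyp}, \eqref{layer} and \eqref{smallH}, these pairs contribute
\[
O(L^{-1}m^{3/2})=O\big((Q/n)m^{1/2}\big).
\]

For $L<|x-y|\le c_*t/Q$, decompose into shells $r<|x-y|\le2r$ with $r=2^lL$. By \eqref{both} and \eqref{layer}, each shell contributes $O(r^{-1-\alpha}(Qr/n)^2)$. Since $\alpha<1$, the sum over $r\ls n/Q$ is $O((Q/n)^{1+\alpha})$.

For $|x-y|>c_*t/Q$, the integrand is at most
\[
C(1+|x-y|/t)|x-y|^{-1-\alpha}\ls(Q/n)^{1+\alpha},
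\]
and $\bar q$ has bounded mass.

Since $Q/n\le m\le1$, we conclude that $|F_{R_a}|\ls(Q/n)m^\theta$. Together with Step 3 and \eqref{disc}, this proves \eqref{convex}. \qed

\section{Proofs of Theorems \ref{T2} and \ref{T3}}\label{S7}

\begin{proof}[Proof of Theorem \ref{T2}]
(i) In \eqref{star}, let $n\to\infty$ and then $n_0\to\infty$. Since $y'$ is bounded, we get $\limsup y(t)/t\le E_\infty$. Fatou's lemma gives the reverse inequality for the lower limit. So $y(t)/t\to E_\infty$, which is the convergence of second moments.

Lemma \ref{virial} with $R=|x|^2/2t$, together with \eqref{Hardy} and \eqref{bdd}, gives $|y''|\ls1/t$. Hence for each $\eta>0$,
\[
y'(t)=\frac{y((1+\eta)t)-y(t)}{\eta t}+O(\eta)=E_\infty+o(1)+O(\eta).
\]
Thus $y'\to E_\infty$, and the energy balance follows from \eqref{ydef}.

(ii) We may assume that the closed balls of radius $\delta$ about the points of $S$ are disjoint. There is $\eta>0$ such that, for all large $t$,
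\begin{equation}\label{noatom}
\mu_t(B(v,\eta))\le2\varepsilon\qquad\text{for all }v\in\Omega_{\delta/4}.
\end{equation}
Otherwise tightness and Theorem \ref{T1} would produce an atom of mass at least $2\varepsilon$ in the closed set $\Omega_{\delta/4}$.

For large $t$, apply \eqref{smallxc} and the Sobolev inequality on each cube of a unit grid that meets $t\Omega_{\delta/4}$, and sum over the cubes. Apply also \eqref{smallH} on balls of radius $\eta t$, and recall that $X_k/t\to V_k\in S$. This gives
\begin{equation}\label{offbounds}
\begin{gathered}
\int_{t\Omega_{\delta/4}}\rho(\rho^\beta+\rho)\,dx\ls\varepsilon^{\beta/2},\\
\sup_{x\in t\Omega_{\delta/4}}\int\big(|x-y|^{-\alpha}+|x-y|^{-1}\big)\,d\bar q(y)\ls\varepsilon^{1/2}+o(1),
\end{gathered}
\end{equation}
and \eqref{offpot} follows.

Let $\zeta$ be smooth and nonincreasing, with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. Define
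\[
g(z)=\int_0^{|z|}r\zeta(r)\,dr,\qquad f(v)=\frac12|v|^2-\sum_{s\in S}\delta^2g\Big(\frac{v-s}\delta\Big).
\]
The eigenvalues of $\nabla^2g$ are $\zeta$ and $\zeta+r\zeta'$, both at most $1$. So $0\le\nabla^2f\le C$ with an absolute constant, and $\nabla^2f$ is the identity on $\Omega_\delta$. Also $f$ is affine on each ball $B(s,\delta/2)$, $s\in S$, and constant near $0$.

Apply Lemma \ref{virial} with $R=tf(x/t)$. For large $t$ the nuclei contribute nothing to $H_R$, and the additional term vanishes. We have $|\nabla R(x)-\nabla R(y)|\ls|x-y|/t$, and this difference is zero if $x\notin t\Omega_{\delta/4}$ and $|x-y|\le\delta t/4$. Pairs with $|x-y|>\delta t/4$ contribute $o(1/t)$ to \eqref{Fbound}. Hence \eqref{H2} and \eqref{offbounds} give
\[
tJ''(t)\ge\int_{t\Omega_\delta}|D\psi|^2dx-C\varepsilon^{\beta/2}-o(1).
\]
By (i), $J(t)/t\to\int f\,d\nu$. Fix $0\le\omega\in C_c^\infty((\frac12,4))$ with $\omega\ge1$ on $[1,2]$. Then
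\[
\int\omega(t/T)J''(t)\,dt=T^{-2}\int\omega''(t/T)J(t)\,dt\longrightarrow\Big(\int f\,d\nu\Big)\int s\,\omega''(s)\,ds=0 .
\]
The last two displays imply \eqref{offkin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For \eqref{CD} we have $-x\cdot\nabla w=w$ and $3P=G$. Lemma \ref{virial} with $R=|x|^2/2t$ therefore gives $ty''=2\cK+\cV$. Put $\mathcal E=\cK+\cV=E-y'$. We obtain the pseudo-conformal law (cf.\ \cite{GV})
\begin{equation}\label{pc}
(t\mathcal E)'=-\cK .
\end{equation}
Since $\mathcal E\to E_b$, the mean of $\cK$ over $[1,T]$ tends to $-E_b$. Thus $E_b\le0$, and the mean of $\cV=\mathcal E-\cK$ tends to $2E_b$.

(i) The bound on $\cV$ follows from $\cV\le\mathcal E$. Suppose that $\mu$ has no atoms. Then for each $\varepsilon>0$, \eqref{noatom} holds for all $v\in\R^3$. By Lemma \ref{small}, every term of $\cV$ that involves the electrons tends to zero. The remaining terms are nonnegative, which contradicts $E_b<0$.

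(ii) We may take $\alpha=\frac12$ and $\beta=\frac13$, so $\theta=\frac16$ and $c_0=\frac1{40}$. Since $E=E_\infty$, inequality \eqref{star} gives
\[
\int_n^{2n}\mathcal E\,dt\ge-Cn^{1-c_0}.
\]
By \eqref{pc}, $t\mathcal E(t)$ is nonincreasing, so the left side is at most $n\mathcal E(n)\log2$. It follows that
\[
-Ct^{1-c_0}\le t\mathcal E(t)\le\mathcal E(1)\qquad(t\ge1).
\]
Now \eqref{pc} gives $\int_1^T\cK\ls T^{1-c_0}$, and $|\cV|\le\cK+|\mathcal E|$ gives the first estimate. If $\operatorname{Lip}f\le1$, the continuity equation yields $|\frac d{dt}\int f\,d\nu_t|\ls t^{-1}\cK^{1/2}$. Integrating over dyadic intervals and using the Cauchy--Schwarz inequality gives the second.

(iii) Let $\psi_0^l\to\psi_0$ in the stated norm. Then $E^l\to E$. By Proposition \ref{exist}, the bounds \eqref{bdd} are uniform in $l$, and $\psi^l(t)\to\psi(t)$ in $L^2$. So $\liminf_ly^l(n)\ge y(n)$, while $y^l(n_0)\le Cn_0$. By \eqref{star},
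\[
\liminf_{l}E^l_\infty\ge\frac{y(n)-Cn_0}{n-n_0}-Cn_0^{-c_0}.
\]
Letting $n\to\infty$ and then $n_0\to\infty$ gives $\liminf_l E_\infty^l\ge E_\infty$. Since $E_b=E-E_\infty$, this is the claim.
\end{proof}

\section{Global existence for clamped nuclei}\label{S8}

The following result is of a standard type \cite{CG,Caz}. We include the argument to cover infinite rank.

\begin{prop}\label{exist}
Let the nuclei be clamped, and assume \eqref{hyp}. Assume also that $\xc\in C^1(0,\infty)$, that $\rho|\xc'(\rho)|\ls\rho^\beta+\rho$, and that $G(\rho)\ge-C(\rho+\rho^s)$ for some $1<s<5/3$. Then each $\psi_0\in H^1$ generates a unique bounded solution, and this solution conserves $E$. The bound \eqref{bdd} is uniform on bounded sets of data, and $\psi(t)\in L^2$ depends continuously on $\psi_0\in H^1$.
\end{prop}

\begin{proof}
On bounded subsets of $H^1$, the map $\psi\mapsto\cN(\psi)$ is the sum of a Lipschitz map $L^2\to L^2$ and a Lipschitz map $L^4\to L^{4/3}$. To see this, use $U\in L^2+L^\infty$, split $\xc$ into small and large densities, and use
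\[
\big\||w|*(|f||g|)\big\|_\infty\ls\|f\|_2\|g\|_{H^1}.
\]
The Strichartz estimates for the pairs $(\infty,2)$ and $(8/3,4)$, applied on short time intervals, then give uniqueness and $L^2$ continuity among bounded solutions.

For existence, let $\Pi_\epsilon$ be a smooth self-adjoint frequency cutoff tending to the identity, and solve
\[
i\partial_t\psi=-\tfrac12\Delta\psi+\Pi_\epsilon\cN(\Pi_\epsilon\psi),\qquad\psi(0)=\Pi_\epsilon\psi_0 .
\]
This equation has a locally Lipschitz nonlinearity. It conserves $\frac12\|\nabla\psi\|_2^2+\cV(\Pi_\epsilon\psi)$ and the $L^2$ norm of each component of $\psi$. By the Hardy and Gagliardo--Nirenberg inequalities,
\[
\cV(f)\ge-\tfrac14\|\nabla f\|_2^2-C(\|f\|_2).
\]
So the approximate solutions are global and uniformly bounded in $H^1$, and all but finitely many components carry uniformly small total mass.

By the Rellich and Arzel\`a--Ascoli theorems, a subsequence converges in $L^2_{\rm loc}$, locally uniformly in time. The limit is a bounded solution. It conserves mass, so the convergence holds in $L^2$, and $\cV$ passes to the limit. Lower semicontinuity gives $E(t)\le E(0)$. Uniqueness and time reversal give equality.
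\end{proof}

\begin{thebibliography}{99}
\bibitem{CL} E. Canc\`es and C. Le Bris, On the time-dependent Hartree--Fock equations coupled with a classical nuclear dynamics, \emph{Math. Models Methods Appl. Sci.} 9 (1999).
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CG} J. M. Chadam and R. T. Glassey, Global existence of solutions to the Cauchy problem for time-dependent Hartree equations, \emph{J. Math. Phys.} 16 (1975).
\bibitem{Der} J. Derezi\'nski, Asymptotic completeness of long-range $N$-body quantum systems, \emph{Ann. of Math.} 138 (1993).
\bibitem{GV} J. Ginibre and G. Velo, On a class of nonlinear Schr\"odinger equations II, \emph{J. Funct. Anal.} 32 (1979).
\bibitem{Graf} G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, \emph{Comm. Math. Phys.} 132 (1990).
\bibitem{HJW} A. Hassell, Q. Jia and X. Wu, Scattering in spacetime cones for the nonlinear Schr\"odinger equation, arXiv:2610.29265.
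\bibitem{Jia} Q. Jia, Scattering for the focusing $H^{1/2}$-critical nonlinear Schr\"odinger equation with large data, arXiv:2608.20072.
\bibitem{KLYY} M. Kawamoto, J. Lee, C. Yang and C. You, Modified scattering for the time-dependent Kohn--Sham equation, arXiv:2605.29331.
\bibitem{KLYY2} M. Kawamoto, J. Lee, C. Yang and C. You, Modified scattering for infinite-rank Hartree--Fock equations, arXiv:2610.38676.
\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998).
\bibitem{LaLi} J.-M. Lasry and P.-L. Lions, A remark on regularization in Hilbert spaces, \emph{Israel J. Math.} 55 (1986).
\bibitem{LL} E. Lenzmann and M. Lewin, Dynamical ionization bounds for atoms, \emph{Anal. PDE} 6 (2013).
\bibitem{LS} B. Liu and A. Soffer, The large time asymptotics of nonlinear multichannel Schr\"odinger equations, arXiv:2501.07732.
\bibitem{MS} C. Marchal and D. G. Saari, On the final evolution of the $n$-body problem, \emph{J. Differential Equations} 20 (1976).
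\bibitem{NY} T. T. Nguyen and C. You, Modified scattering for long-range Hartree equations of infinite rank near vacuum, preprint (2024).
\bibitem{PS} F. Pusateri and I. M. Sigal, Long-time behaviour of time-dependent density functional theory, \emph{Arch. Ration. Mech. Anal.} 241 (2021); arXiv:1909.10073.
\bibitem{SS} I. M. Sigal and A. Soffer, The $N$-particle scattering problem: asymptotic completeness for short-range systems, \emph{Ann. of Math.} 126 (1987).
\bibitem{SW} A. Soffer and X. Wu, On the large time asymptotics of Schr\"odinger type equations with general data, arXiv:2203.00724.
\bibitem{Tao} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, \emph{Dyn. Partial Differ. Equ.} 4 (2007).
\end{thebibliography}

\end{document}
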